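\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qa}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\title{Ax-Lindemann for $\A_g$ along germs with algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
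We prove that the Ax-Lindemann theorem for $\A_g$ remains true when algebraic subvarieties of Siegel space are replaced by arbitrary germs, convergent or not, whose Taylor coefficients are algebraic numbers. This follows from a zero estimate for Siegel modular forms which is uniform in the germ and has the optimal dependence on the weight.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we extend the Ax-Lindemann theorem for $\A_g$, $g\ge1$, to a class of germs which are not required to satisfy any algebraic or differential equation. Let $\pi_g:\Hh_g\to\A_g$ be the uniformisation by Siegel space, and put $n=g(g+1)/2$. A \emph{germ} in $\Hh_g$ is a symmetric matrix $z$ with entries in $\C[[t_1,\dots,t_m]]$ and with $z(0)\in\Hh_g$. It is an \emph{arc} if $m=1$. It is \emph{defined over} a field $k\subset\C$ if all its Taylor coefficients, including the constant term, lie in $k$.

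\begin{thm}\label{main}
Let $V\subset\A_g$ be a complex subvariety, and let $z$ be a germ defined over $\Qa$ which lies in $\pi_g^{-1}(V)$. Then $z$ lies in a weakly special subvariety $W\subset\pi_g^{-1}(V)$.
\end{thm}

Equivalently, the Zariski closure of $\pi_g(z)$ is weakly special for every germ $z$ defined over $\Qa$.

Pila and Tsimerman \cite{PT} obtained this conclusion for algebraic subvarieties of $\Hh_g$. Their theorem was extended to all Shimura varieties in \cite{KUY} and then strengthened to the Ax-Schanuel theorem \cite{MPT}; see also \cite{BT,BCFN}. These results exploit algebraic relations among the entries of $z$. For an arc with algebraically independent entries, Ax-Schanuel gives only $\dim V\ge1$. Non-algebraic subvarieties have been treated by Ullmo-Yafaev \cite{UY}, Giacomini \cite{GI} and, for the ball, Labourie-Mozes \cite{LM}, using their behaviour at the boundary of the domain. Theorem \ref{main} is local, and its hypothesis is arithmetic. We deduce it from a result for arbitrary coefficient fields, Theorem \ref{general}, which also contains the theorem of \cite{PT} in full (Remark \ref{classical}).

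In fact only finitely many Taylor coefficients matter, and we determine how many up to a constant factor. For an arc $z$ and a submanifold $W\subset\Hh_g$, let $\ord(z,W)$ be the largest $e\le\infty$ such that $z$ lies in $W$ modulo $t^e$.

\begin{thm}\label{quant}
There is a constant $c=c(g)$ with the following property. Let $f_1,\dots,f_s$ be Siegel modular forms of weight at most $d$, where $d\ge1$, with arbitrary complex coefficients. Let $V\subset\A_g$ be their common zero locus. For every arc $z$ defined over $\Qa$ with $\pi_g(z(0))\in V$ there is a weakly special subvariety $W\subset\pi_g^{-1}(V)$ such that
$$\min_j\ \ord_t f_j(z)\ \le\ c\,d^{\,n}\,\ord(z,W).$$
\end{thm}

For example, suppose that $z(0)$ lies in no proper special subvariety and that $z'(0)\ne0$. Then no nonzero form of weight $d$ vanishes along $z$ to order greater than $c\,d^n$, however the algebraic coefficients of $z$ are chosen. Theorem \ref{quant} can also be read as a transcendence statement. Take any arc in $\pi_g^{-1}(V)$ with $z'(0)\neq0$, centred at a point which lies on no weakly special subvariety of $\pi_g^{-1}(V)$ of positive dimension. Then one of its Taylor coefficients of order at most $c\,d^n$ has a transcendental entry.

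We also obtain a version with derivatives. Siegel modular functions and their derivatives generate a field of transcendence degree $g(2g+1)$ over $\C$ \cite{BZ}. Nothing is lost on restricting to a non-special arc defined over $\Qa$, even if all power series with algebraic coefficients are added to the base field.

\begin{thm}\label{deriv}
Let $z$ be an arc defined over $\Qa$ which lies in no proper weakly special subvariety of $\Hh_g$. Let $y_1,\dots,y_n$ be modular functions of level $3$ which are local coordinates at $z(0)$. Then the values at $z$ of the $y_i$ and all their partial derivatives generate a field of transcendence degree $g(2g+1)$ over the compositum $\C\cdot\Qa((t))\subset\C((t))$.
\end{thm}

These results are sharp in three respects, as we show in \S7. The exponent $n$ in Theorem \ref{quant} cannot be lowered. Theorem \ref{main} fails over a suitable field of transcendence degree one. Finally, the Ax-Schanuel inequality fails for germs defined over $\Qa$. Theorem \ref{main} passes at once to Shimura varieties of abelian type, since up to finite covers these are special subvarieties of some $\A_g$. We do not treat the remaining types.

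The proofs rest on the observation that a derivation of the field $\C$ acts on Taylor expansions along a $\Qa$-germ as an algebraic vector field on the bundle of frames over $\A_g$. The use of derivations of $\C$ in such questions goes back to Buium \cite{BU}. We describe the subvarieties invariant under this vector field by applying Ax-Schanuel to many independent copies of them. This is the device by which Freitag-Scanlon \cite{FS} and Pila-Scanlon \cite{PS} prove minimality of the differential equations of uniformising maps. The zero estimate follows the pattern of Nesterenko's descent \cite{NE}; Binyamini \cite{BIN} found the same growth $d^n$ when counting solutions in differential fields. The arithmetic input is W\"ustholz's theorem on linear relations among periods. For earlier applications of transcendence theory to the derivative of a uniformising map, see \cite{WW,GUY}.

After fixing notation in \S2, we study the action of derivations on Taylor coefficients in \S3 and the invariant subvarieties in \S4. The zero estimate is proved in \S5. Theorems \ref{main}--\ref{deriv} are deduced in \S6, and \S7 contains the examples.

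\section{Conventions and notation}

\subsection{Frames}

Let $G=\Sp_{2g}$, with Lie algebra $\g$, and let $\check\Hh_g\supset\Hh_g$ be the Lagrangian Grassmannian. Let $\Gamma\subset G(\Z)$ be the principal congruence subgroup of level $3$. We work with the covering
$$\pi:\Hh_g\to\A=\Gamma\backslash\Hh_g,$$
whose base is a smooth fine moduli space defined over $\Qa$.

Let $\mathcal H$ be the first de Rham cohomology of the universal family. It carries a symplectic form, the Gauss-Manin connection $\nabla$, and the Hodge subbundle $\mathcal F$. Let $\rho:P\to\A$ be the principal $G$-bundle of symplectic frames $u:\C^{2g}\to\mathcal H_x$. On $P$ we have the $\g$-valued form $\theta=u^{-1}\nabla u$ and the map
$$\phi:P\to\check\Hh_g,\qquad \phi(u)=u^{-1}\mathcal F.$$
All these objects are defined over $\Qa$, and $d\theta+\theta\wedge\theta=0$.

There is a flat frame $\sigma:\Hh_g\to P$ with $\phi(\sigma(\tau))=\tau$. It is a scalar multiple of an integral basis of singular cohomology. The map $(\tau,\gamma)\mapsto\sigma(\tau)\gamma$ identifies $P$ with $\Gamma\backslash(\Hh_g\times G(\C))$, and in these coordinates
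\begin{equation}\label{coords}
\rho=\pi(\tau),\qquad\phi=\gamma^{-1}\tau,\qquad\theta=\gamma^{-1}d\gamma .
\end{equation}
Hence $(\theta,d\phi):TP\to\g\oplus\phi^*T\check\Hh_g$ is an isomorphism. For $\xi\in\g_\C$ we let $v_\xi$ be the algebraic vector field on $P$ with
$$\theta(v_\xi)=\xi,\qquad d\phi(v_\xi)=0.$$

\subsection{Special and weakly special subvarieties}\label{special}

We recall some standard facts; see \cite{MO} and \cite[\S2.4]{PT}. A special subvariety $X\subset\Hh_g$ is an orbit of $M(\R)^+$, where $M$ is the derived group of its generic Mumford-Tate group. The $\Q$-simple factors $M_1,\dots,M_r$ of $M$ give a decomposition
$$X=X_1\times\dots\times X_r,$$
which comes from a decomposition of flag varieties defined over $\Qa$. Put $S_i=(\Gamma\cap M_i(\R)^+)\backslash X_i$, with uniformisation $\pi_i:X_i\to S_i$. The natural map
$$\psi:S=S_1\times\dots\times S_r\to\A$$
is finite and unramified, with image $\pi(X)$. The $S_i$, the map $\psi$, and all special subvarieties of $S$ are defined over $\Qa$. Special points of $X$ have algebraic coordinates.

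For $I\subset\{1,\dots,r\}$ we write $X_I$, $S_I$, $M_I$ for the partial products. The weakly special subvarieties are those of the form $X_I\times\{\text{point}\}$. A point of $S$ with coordinates in an extension of $\Qa$ is \emph{Hodge generic} if it lies in no proper special subvariety, and likewise for subvarieties. Any finite product of the $S_i$, such as $\A^m$, arises in the same way for a larger $g$.

Let $Z\subset S$ be an irreducible complex subvariety, and let $\tau$ lie in a component of the preimage of its smooth locus. Let $N(Z)$ be the identity component of the Zariski closure of the corresponding monodromy group.

\begin{lemma}[Deligne, Andr\'e \cite{AN}, Moonen \cite{MO}]\label{monodromy}
The group $N(Z)$ is semisimple, and $N(Z)(\R)^+\cdot\tau$ uniformises the smallest weakly special subvariety containing $Z$. If $Z$ is Hodge generic, then $N(Z)$ is the product of those $M_i$ for which $Z\to S_i$ is not constant.
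\end{lemma}

We write $\delta(Z)=\dim\big(\Lie N(Z)_\C\cdot\tau\big)$ for the dimension of this weakly special subvariety. Both $\dim N(Z)$ and $\delta(Z)$ are unchanged by $\psi$, and neither increases under projection to a partial product.

\begin{lemma}\label{goursat}
Let $x=(x_1,\dots,x_r)$ be a point of $S$ which is not Hodge generic, although each $x_i$ is Hodge generic in $S_i$. Then for some $i\ne j$ the point $(x_i,x_j)$ lies on a special subvariety of $S_i\times S_j$ which is finite over both factors.
\end{lemma}

\begin{proof}
The Lie algebra attached to the smallest special subvariety through $x$ is a proper subalgebra of $\bigoplus\Lie M_i$ which maps onto each simple summand. By the Goursat-Ribet lemma, its projection to some pair of summands is the graph of an isomorphism.
\end{proof}

\subsection{Germs and arcs}

Weakly special subvarieties are totally geodesic complex submanifolds. So those passing through $\tau$ are open subsets of linear subspaces in the Harish-Chandra coordinates centred at $\tau$ \cite[Ch.~II]{SAT}.

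\begin{lemma}\label{arcs}
For every germ $z$ there are positive integers $a_1,\dots,a_m$ such that $z$ and the arc $z(t^{a_1},\dots,t^{a_m})$ lie in the same weakly special subvarieties.
\end{lemma}

\begin{proof}
The Harish-Chandra coordinates of $z$, centred at $z(0)$, span a finite dimensional space $E$ of power series. It suffices to make the substitution injective on $E$. Give the variables positive real weights which are linearly independent over $\Q$. Then $E$ has a basis whose members have distinct monomials of least weight. After a small rational perturbation of the weights, these monomials are still the unique ones of least weight, and their weights are still distinct. Now clear denominators.
\end{proof}

\subsection{Derivations}

Let $D$ be a derivation of a $\Qa$-algebra $R$, and let $u$ be an $R$-point of a variety defined over $\Qa$. We write $Du$ for the tangent vector at $u$ which sends a function $h$ defined over $\Qa$ to $D(h(u))$. A derivation $\partial$ of $\C$ acts on $\C[[t]]$ coefficient by coefficient. It commutes with $d/dt$ and does not decrease $\ord_t$.

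\section{Derivations and Taylor coefficients}

\begin{lemma}\label{field}
Let $\partial$ be a derivation of $\C$, let $z$ be an arc with $\partial z=0$, and put $\alpha=\sigma(z)\in P(\C[[t]])$. Then $\partial\alpha=v_\xi(\alpha)$ for some $\xi\in\g_\C$.
\end{lemma}

\begin{proof}
Since $\sigma$ is flat, $\theta(d\alpha/dt)=0$. Evaluating $d\theta+\theta\wedge\theta=0$ on the commuting derivations $\partial$ and $d/dt$ gives $\frac{d}{dt}\theta(\partial\alpha)=0$. So $\xi=\theta(\partial\alpha)$ lies in $\g_\C$. Moreover $d\phi(\partial\alpha)=\partial z=0$.
\end{proof}

\begin{lemma}\label{choice}
Let $k\subset\C$ be algebraically closed and let $z$ be an arc defined over $k$. There are an algebraically closed field $k'$ with $k\subset k'\subset\C$ and a derivation $\partial$ of $\C$ such that
$$\sigma(z)\in P(k'[[t]])\qquad\text{and}\qquad k'\cap\ker\partial=k.$$
\end{lemma}

\begin{proof}
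The arc $\alpha=\sigma(z)$ is determined recursively by $\alpha(0)$ and the equations $\theta(d\alpha/dt)=0$ and $\phi(\alpha)=z$. So we may take for $k'$ the algebraic closure of $k(\alpha(0))$. Let $b_1,\dots,b_l$ be a transcendence basis of $k'$ over $k$, and choose $\lambda_1,\dots,\lambda_l\in\Qa$ linearly independent over $\Q$. Put $\partial k=0$ and $\partial b_j=\lambda_jb_j$, and extend $\partial$ to $\C$.

The monomials in the $b_j$ are eigenvectors of $\partial$ with distinct eigenvalues. If a nonzero quotient of coprime polynomials in the $b_j$ is killed by $\partial$, then numerator and denominator are eigenvectors with the same eigenvalue, so the quotient lies in $k$. Finally, if $\partial$ kills an element of $k'$, it kills the coefficients of its minimal polynomial over $k(b_1,\dots,b_l)$. That element therefore lies in $k$.
\end{proof}

Our only arithmetic input is the following theorem. It says that every linear relation over $\Qa$ among the periods of the first and second kind of an abelian variety comes from its endomorphisms.

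\begin{thm}[W\"ustholz \cite{WU}; see \cite{HW}]\label{wustholz}
Let $A$ be an abelian variety over $\Qa$, with comparison isomorphism $\Pi:H^1_{\rm dR}(A)\otimes\C\to H^1(A,\C)$. The smallest subspace of $\Hom_{\Qa}\big(H^1_{\rm dR}(A),H^1(A,\Qa)\big)$ whose complexification contains $\Pi$ is the space of all $\End(A)$-linear maps.
\end{thm}

\begin{lemma}\label{transc}
Let $1\le e\le\infty$ and let $z$ be an arc. If both $z$ and $\pi(z)$ are defined over $\Qa$ modulo $t^e$, then $z$ is constant modulo $t^e$.
\end{lemma}

\begin{proof}
Suppose that $z=\tau+\eta t^l+\cdots$ with $\eta\ne0$ and $1\le l<e$. Then $\tau$, $\eta$, $\pi(\tau)$ and $d\pi(\eta)$ are all algebraic. Let $A$ be the abelian variety at $\pi(\tau)$, put $H=H^1(A,\C)$, and let $F=H^{1,0}$. Let $\beta:F\to H/F$ be the Kodaira-Spencer map in the direction $d\pi(\eta)$. In the frame $\sigma(\tau)$, the subspace $F$ is the point $\tau\in\check\Hh_g$ and $\beta$ is the tangent vector $\eta$. So $\beta\neq0$, and the subspace
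$$E=\{(a,b)\in F\oplus H:\ b\bmod F=\beta(a)\}\subset H\oplus H$$
is defined over $\Qa$ both in de Rham and in singular cohomology.

The linear maps which carry the de Rham copy of $E$ into the singular copy form a subspace defined over $\Qa$ and containing $\Pi$. By Theorem \ref{wustholz} this subspace contains $p\circ\Pi$, where $p$ is the projection onto $H^{0,1}$ along $F$. So $(a,b)\in E$ implies $(0,pb)\in E$. Then $pb\in F\cap H^{0,1}=0$, and hence $\beta(a)=0$. This contradicts $\beta\ne0$.
\end{proof}

\section{Invariant subvarieties}

All fields in this section contain $\Qa$ and have at most the cardinality of $\C$. For an algebraically closed such field $\kappa$ we fix an embedding $\kappa\to\C$ over $\Qa$. If $x$ is a point of $S$ over an extension of $\kappa$, we write $N(x/\kappa)$ and $\delta(x/\kappa)$ for the invariants of the complex variety obtained by base change from the locus of $x$ over $\kappa$.

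We need a differential form of the Ax-Schanuel theorem of \cite{MPT}. For completeness we include the short proof, which is that of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, following Ax \cite{AX}.

\begin{prop}\label{AS}
Let $(L,D)$ be an algebraically closed differential field with field of constants $\kappa$. Let $u\in P^m(L)$ satisfy $\theta(Du)=0$, and put $x=\rho(u)$. Then
$$\trdeg_\kappa\kappa(u)\ge\dim N(x/\kappa),\qquad
\trdeg_\kappa\kappa(x,\phi(u))\ge\delta(x/\kappa).$$
\end{prop}

\begin{proof}
Write
$$u^*\theta=\sum_{i=1}^l\epsilon_i\otimes\omega_i\ \in\ \g_\kappa^m\otimes_\kappa\Omega_{L/\kappa}$$
with $l$ minimal. The Lie derivative $d\iota_D+\iota_Dd$ kills $u^*\theta$, because $\theta(Du)=0$ and $d\theta=-\theta\wedge\theta$. So it kills each $\omega_i$. Applying it to a shortest $L$-linear relation, normalised to have a coefficient $1$, shows that the $\omega_i$ are linearly independent over $L$. The identity
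$$\sum_i\epsilon_i\otimes d\omega_i=-\sum_{i<j}[\epsilon_i,\epsilon_j]\otimes\omega_i\wedge\omega_j$$
then shows that the $\epsilon_i$ span a Lie algebra $\h$.

Let $Y$ be the locus of $u$ over $\kappa$, and extend scalars to $\C$. On a smooth dense open subset $Y^\circ$, the form $\theta$ maps each tangent space onto $\h$. Let $(\tau,\gamma)\in\Hh_g^m\times G(\C)^m$ lie over a general point of $Y^\circ$. By \eqref{coords}, the monodromy group of $Y^\circ$ lies in $\gamma H\gamma^{-1}$, where $H$ is the connected Lie subgroup with Lie algebra $\h$. This monodromy group is commensurable with that of the locus of $x$. Hence $N=N(x/\kappa)$ lies in the Zariski closure of $\gamma H\gamma^{-1}$.

By a theorem of Chevalley \cite[\S7.9]{BO}, the Lie algebra of the Zariski closure of $H$ has derived algebra $[\h,\h]$. Since $N$ is semisimple, $\Lie N_\C\subset\gamma\h\gamma^{-1}$. So $\dim Y\ge\dim\h\ge\dim N$.

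Differentiating $\phi=\gamma^{-1}\tau$ shows that a tangent vector $\eta$ with $d\rho(\eta)=0$ and $d\phi(\eta)=0$ satisfies $\theta(\eta)\cdot\gamma^{-1}\tau=0$. So the rank of $(\rho,\phi)$ on $Y^\circ$ is at least
$$\dim(\h\cdot\gamma^{-1}\tau)\ \ge\ \dim(\Lie N_\C\cdot\tau)=\delta(x/\kappa).\qedhere$$
\end{proof}

We apply this to solutions of the equation found in Lemma \ref{field}.

\begin{prop}\label{rigid}
Let $\partial$ be a derivation of $\C$, and let $(L,D)$ be a differential field extending $(\C,\partial)$. Let $L_0$ be its field of constants and put $K=\C\cdot L_0$. Suppose that $u\in P(L)$ satisfies $Du=v_\xi(u)$ with $\xi\in\g_\C$, and that $\rho(u)=\psi(x)$ for a Hodge generic point $x\in S(L)$, with $\psi:S\to\A$ as in \S\ref{special}. Put
$$I=\{i:\ x_i\notin S_i(\C)\ \text{and}\ Dx_i\ne0\}.$$
Then
$$\trdeg_KK(x_I)=\dim S_I,\qquad\trdeg_KK(u)\ge\dim M_I.$$
In particular, the locus of $x$ over $\C$ has the form $S_I\times Z'$.
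\end{prop}

\begin{proof}
For $i\notin I$ the point $x_i$ is defined over $\C$ or over $L_0$, hence over $K$. So the last assertion follows from the first.

Let $a$ and $b$ be the two transcendence degrees in the statement. Choose a finitely generated extension $k_0\subset\C$ of $\Qa$ such that $x_I$ and $u$ already have transcendence degrees $a$ and $b$ over $k_0L_0$, and such that every $x_i$ with $i\notin I$ is defined over $k_0L_0$.

For $m\ge1$ let $L_m$ be an algebraic closure of the fraction field of the domain
$$L\otimes_\C\dots\otimes_\C L\otimes_\C\C[G],$$
with $m$ copies of $L$. Let $\gamma\in G(L_m)$ be the generic point. Extend $D$ to $L_m$ by letting it act on each copy of $L$ and putting $D\gamma=\gamma\xi$. Let $\kappa$ be the field of constants of $L_m$; it contains every copy of $L_0$. We write $u^{(j)}$ and $x^{(j)}$ for the copies of $u$ and $x$.

We claim that $(x_I^{(1)},\dots,x_I^{(m)})$ is Hodge generic in $S_I^m$. Otherwise, by Lemma \ref{goursat}, two of its coordinates lie on a finite special correspondence. They cannot belong to the same copy, since $x$ is Hodge generic. They cannot belong to different copies, since these are algebraically independent over $\C$ and $x_i\notin S_i(\C)$ for $i\in I$. This proves the claim.

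No coordinate of this point is defined over $\kappa$, since $Dx_i\ne0$ for $i\in I$. By Lemma \ref{monodromy}, its monodromy group over $\kappa$ is therefore $M_I^m$.

Now consider
$$\tilde u=(u^{(1)}\gamma^{-1},\dots,u^{(m)}\gamma^{-1})\in P^m(L_m).$$
Each component of $\theta(D\tilde u)$ equals $\gamma\xi\gamma^{-1}-(D\gamma)\gamma^{-1}=0$, so Proposition \ref{AS} applies. The components of $\phi(\tilde u)$ are the points $\gamma\,\phi(u^{(j)})$, and $\phi(u^{(j)})$ is defined over $\kappa$ because $d\phi(v_\xi)=0$. Put $C=\dim G+\trdeg_{\Qa}k_0$. Adjoining $\gamma$ and $k_0$ to $\kappa$ first, we obtain
\begin{align*}
m\dim S_I&\le\trdeg_\kappa\kappa\big(\rho(\tilde u),\phi(\tilde u)\big)\le C+ma,\\
m\dim M_I&\le\trdeg_\kappa\kappa(\tilde u)\le C+mb.
\end{align*}
As $C$ does not depend on $m$, the proposition follows on letting $m\to\infty$.
\end{proof}

\section{A zero estimate}

\subsection{Degrees}

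Fix a finite cover of $\A$ by affine open sets $\mathcal U$, defined over $\Qa$, on which $\det\mathcal F$ is trivial. For each of them fix closed embeddings over $\Qa$
$$\mathcal U\subset\mathbb A^p,\qquad U=\rho^{-1}(\mathcal U)\subset\mathbb A^p\times\mathbb A^q,$$
such that $\rho$ is the first projection. Lift the fields $v_\xi$, linearly in $\xi$, to polynomial vector fields on $\mathbb A^{p+q}$.

Given a derivation $\partial$ of $\C$ and $\xi\in\g_\C$, let
$$D=\partial+v_\xi$$
act on $\C[\mathbb A^{p+q}]$, with $\partial$ acting on coefficients. We call a subvariety $Y$ \emph{invariant} if $D$ preserves its ideal $I(Y)$. For example, $U$ is invariant.

Given $d\ge1$, we say that a polynomial has \emph{size at most $a$} if it has degree at most $ad$ in the first $p$ variables and at most $a$ in the last $q$. Such polynomials are the sections of $\mathcal L^a$, where $\mathcal L=\mathcal O(d,1)$ on $\mathbf P=\mathbb P^p\times\mathbb P^q$. We write $\deg Y$ for the degree of the closure of $Y$ with respect to the very ample bundle $\mathcal L$. There is an integer $c_0$, depending only on $g$, such that:
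\begin{enumerate}
\item $U$ is cut out by polynomials of size at most $c_0$;
\item $D$ increases size by at most $c_0$;
\item every modular form of weight at most $d$ is given on $U$, in the chosen trivialisation, by a polynomial of size at most $c_0$;
\item $\deg U\le c_0d^n$.
\end{enumerate}
Here (3) holds because the ring of modular forms is finitely generated \cite{IG}. Property (4) holds because the image of $U$ in $\mathbb P^p$ has dimension $n$, so that $\deg U$ is a polynomial in $d$ of degree at most $n$. The constants $c_1,c_2$ below also depend only on $g$.

The next lemma is a standard application of multiplier ideals.

\begin{lemma}\label{generate}
Let $Y$ be an irreducible component of the zero set of a family of nonzero polynomials of size at most $a$. Then $I(Y)$ is generated at the generic point of $Y$ by its elements of size at most $c_1a$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf on $\mathbf P$ generated by the given sections of $\mathcal L^a$. Let $\lambda\le p+q$ be its log canonical threshold at the generic point of $Y$, and let $\mathcal J$ be the multiplier ideal of $\mathfrak a^\lambda$.

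On a log resolution, let $r_E$ and $k_E$ be the orders of $\mathfrak a$ and of the relative canonical divisor along a prime divisor $E$. At the generic point of $Y$, the ideal $\mathcal J$ is defined by the conditions
$$\ord_Eh\ge\lfloor\lambda r_E\rfloor-k_E$$
for the divisors $E$ with centre $\overline Y$. By the choice of $\lambda$ these bounds are at most $1$, and one of them equals $1$. So $\mathcal J$ agrees with $I(Y)$ at this point.

By Nadel vanishing \cite[\S9.4]{LAZ}, the sheaf $\omega_{\mathbf P}\otimes\mathcal L^b\otimes\mathcal J$ has no higher cohomology for $b>\lambda a$. By Castelnuovo-Mumford regularity it is globally generated for $b>\lambda a+p+q$. Since $\omega_{\mathbf P}^{-1}$ is globally generated, so is $\mathcal L^b\otimes\mathcal J$ for such $b$. We may take $c_1=2(p+q)+1$.
\end{proof}

Let $f_1,\dots,f_s$ be modular forms of weight at most $d$, and let $U_f\subset U$ be their common zero set. Call an irreducible subvariety of $U$ \emph{final} if it is contained in an invariant irreducible subvariety of $U_f$.

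\begin{lemma}\label{cut}
If an irreducible subvariety $Y\subset U_f$ is not final, there is $h\in I(Y)$ such that $Dh\notin I(Y)$ and $Dh$ has size at most $c_2$.
\end{lemma}

\begin{proof}
For $a\ge c_0$ consider the zero set of the elements of $I(Y)$ of size at most $a$. Let $Z_a$ be the union of its components which contain $Y$. Then $Z_a\subset U_f$, so no component $Y'$ of $Z_a$ is invariant. By Lemma \ref{generate}, for each $Y'$ there is $h\in I(Y')\subset I(Y)$ of size at most $c_1a$ with $Dh\notin I(Y')$.

If all these polynomials $Dh$ lie in $I(Y)$, then $\dim Z_{c_1a+c_0}<\dim Z_a$. Starting from $a=c_0$, this can happen at most $\dim U$ times in succession.
\end{proof}

\subsection{Orders of contact}

Let $\alpha\in U(\C[[t]])$. A \emph{branch} $B$ of a subvariety $Y$ at $\alpha(0)$ is given by a minimal prime of the completed local ring of $Y$. We write $\mathcal O_B$ for the quotient, and $\ord(\alpha,B)$ for the largest $e\le\infty$ such that $\alpha$ lies in $B$ modulo $t^e$.

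\begin{thm}\label{zero}
Suppose that $\partial\alpha=v_\xi(\alpha)$ and $\alpha(0)\in U_f$. Then there are an invariant irreducible subvariety of $U_f$ and a branch $B$ of it at $\alpha(0)$ such that
$$\min_j\ \ord_tf_j(\alpha)\le c\,d^n\ord(\alpha,B),$$
where $c$ depends only on $g$.
\end{thm}

\begin{proof}
For every polynomial $h$ we have $(Dh)(\alpha)=\partial(h(\alpha))$, and therefore
\begin{equation}\label{monotone}
\ord_t(Dh)(\alpha)\ge\ord_th(\alpha).
\end{equation}
In particular the point $\alpha(0)$ is invariant, hence final.

We may assume that $c_2\ge c_0$. To each irreducible $Y\subset U$ through $\alpha(0)$ which is not final we attach a polynomial $h_Y\notin I(Y)$ of size at most $c_2$. If $Y\not\subset U_f$ we take one of the $f_j$. Otherwise we take the polynomial $Dh$ of Lemma \ref{cut}.

Start from the cycle $[U]$. Repeatedly replace each component $Y$ which is not final by the divisor of $h_Y$ on $Y$, discarding the components which miss $\alpha(0)$. After at most $\dim U$ rounds we reach a cycle $\sum n_Y[Y]$ all of whose components are final. By B\'ezout's theorem,
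\begin{equation}\label{degree}
\sum n_Y\deg Y\le c\,d^n,\qquad c=c_0c_2^{\dim U}.
\end{equation}

Fix an integer $\nu$ with $1\le\nu\le\min_j\ord_tf_j(\alpha)$. Let $\q$ be the kernel of the map $\C[U][t]\to\C[t]/(t^\nu)$ given by evaluation at $\alpha$. For irreducible $Y$ through $\alpha(0)$, let $R_Y$ be the local ring of $Y\times\mathbb A^1$ at $(\alpha(0),0)$, and let
$$\mu(Y)=\mult(\q,R_Y)$$
be the Hilbert-Samuel multiplicity. For the properties of multiplicities used below see \cite[\S14]{MAT}. In the regular ring $R_U$ the ideal $\q$ is a parameter ideal of colength $\nu$, so $\mu(U)=\nu$.

Suppose that $Y$ is not final. We claim that $h_Y\in\q R_Y$. If $h_Y=f_j$ this follows from the choice of $\nu$. If $h_Y=Dh$ with $h\in I(Y)$, then \eqref{monotone} gives $Dh\in\q+(h)$, as required. So for every $l\geq1$ there is an exact sequence
$$R_Y/\q^{l-1}\xrightarrow{\ h_Y\ }R_Y/\q^l\longrightarrow R_Y/(\q^l,h_Y)\longrightarrow0 .$$
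Comparing lengths as $l\to\infty$ gives $\mu(Y)\le\mult(\q,R_Y/h_Y)$. By the associativity formula, the right side is $\sum_{Y'}\ord_{Y'}(h_Y)\,\mu(Y')$, summed over the components $Y'$ of the divisor of $h_Y$ through $\alpha(0)$. Thus the total of $\mu$ does not decrease during our procedure, and
\begin{equation}\label{total}
\nu\le\sum n_Y\,\mu(Y).
\end{equation}

Let $e$ be the maximum of $\ord(\alpha,B)$ over the finitely many branches $B$ of the components of our cycle. It does not depend on $\nu$. Each such branch lies in a branch of an invariant irreducible subvariety of $U_f$, whose order of contact with $\alpha$ is at least as large. So it suffices to prove that $\nu\le c\,d^ne$, and we may assume that $e$ is finite.

Let $Y$ be a component of the cycle. Then $\mu(Y)=\sum_B\mult(\q,\mathcal O_B[[t]])$, summed over its branches. Choose a system of parameters $\ell_1,\dots,\ell_b$ of $\mathcal O_B$ which generates a reduction of the maximal ideal, and lift it to the completed local ring of $U$. The ideal $\q\,\mathcal O_B[[t]]$ contains $t^e$ and the elements $\ell_i-\ell_i(\alpha)$. Hence
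\begin{align*}
\mult(\q,\mathcal O_B[[t]])
&\le\mult\big((t^e,\ell_1-\ell_1(\alpha),\dots,\ell_b-\ell_b(\alpha)),\mathcal O_B[[t]]\big)\\
&=e\,\mult\big((t,\ell_1,\dots,\ell_b),\mathcal O_B[[t]]\big)\\
&=e\,\mult(\mathcal O_B).
\end{align*}
Summing over $B$ gives $\mu(Y)\le e\,\mult_{\alpha(0)}Y\le e\deg Y$. With \eqref{degree} and \eqref{total} this yields $\nu\le c\,d^ne$.
\end{proof}

\section{Proof of Ax-Lindemann for germs}

We first prove a statement valid for any coefficient field. It shows that the conclusion of Theorem \ref{quant} can fail only through a factor in which the arc and its image are defined over the same field.

\begin{thm}\label{general}
Let $f_1,\dots,f_s$ and $V$ be as in Theorem \ref{quant}. Let $k\subset\C$ be algebraically closed, and let $z$ be an arc defined over $k$ with $\tau=z(0)\in\pi_g^{-1}(V)$. Then there are $e\le\infty$ with
$$\min_j\ \ord_tf_j(z)\le c\,d^ne,$$
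a special subvariety $X=X_1\times\dots\times X_r$ containing $z$ modulo $t^e$, and a subset $I\subset\{1,\dots,r\}$, such that:
\begin{enumerate}
\item the weakly special subvariety $X_I\times\{(\tau_i)_{i\notin I}\}$ lies in $\pi_g^{-1}(V)$;
\item for each $i\notin I$, either the component $z_i$ is constant modulo $t^e$, or $\pi_i(z_i)$ is defined over $k$ modulo $t^e$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\alpha=\sigma(z)$. Choose $k'$ and $\partial$ by Lemma \ref{choice}, and then $\xi$ by Lemma \ref{field}. Choose one of the open sets $U$ of \S5 containing $\alpha(0)$. Theorem \ref{zero} gives an invariant irreducible $Y\subset U_f$ and a branch $B$ of $Y$ such that $e=\ord(\alpha,B)$ satisfies the required inequality.

The derivation $D$ preserves the maximal ideal at $\alpha(0)$, so it extends to the completed local ring of $Y$. In characteristic zero a derivation preserves minimal primes. Hence $D$ acts on $\mathcal O_B$ and on its fraction field $L$. The tautological point $u\in P(L)$ has locus $Y$ over $\C$ and satisfies $Du=v_\xi(u)$. Evaluation at $\alpha$ is a homomorphism
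\begin{equation}\label{evaluation}
\mathcal O_B\to\C[[t]]/(t^e)
\end{equation}
which carries $D$ to $\partial$. Here $t^\infty=0$.

Consider the smallest special subvariety of $\A$ containing $\rho(Y)$. Its preimage in $\Hh_g$ has finitely many components through $\tau$. Since $\mathcal O_B$ is a domain, the lift of $\rho|_B$ to the formal neighbourhood of $\tau$ lies in one of these components, say $X=X_1\times\dots\times X_r$. By \eqref{evaluation}, $z$ lies in $X$ modulo $t^e$. Composing the lift with the $\pi_i$ gives a point $x\in S(\mathcal O_B)$ with $\psi(x)=\rho(u)$. As a point of $S(L)$ it is Hodge generic, and \eqref{evaluation} sends $x_i$ to $\pi_i(z_i)$.

Define $I$ as in Proposition \ref{rigid}. The locus of $x$ over $\C$ is then $S_I\times Z'$. It maps into $V$ and contains the centre $(\pi_i(\tau_i))_i$. This proves (1).

Now let $i\notin I$. If $x_i\in S_i(\C)$, then $z_i$ is constant modulo $t^e$. Otherwise $Dx_i=0$, so $\partial$ kills $\pi_i(z_i)$ modulo $t^e$. The arc $\pi(z)$ is defined over $k'$, and $\psi$ is finite, unramified and defined over $\Qa$. So $\pi_i(z_i)$ is defined over $k'$ modulo $t^e$. Since $k'\cap\ker\partial=k$, this proves (2).
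\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Apply Theorem \ref{general} with $k=\Qa$. Let $i\notin I$, and suppose that $\pi_i(z_i)$ is defined over $\Qa$ modulo $t^e$. Complete $z_i$ to an arc $z^*$ in $X$ by choosing a special point in each of the other factors. Then $z^*$ and $\pi(z^*)$ are both defined over $\Qa$ modulo $t^e$. By Lemma \ref{transc}, $z^*$ is constant modulo $t^e$.

So $z_i$ is constant modulo $t^e$ for every $i\notin I$. The weakly special subvariety $W=X_I\times\{(\tau_i)_{i\notin I}\}$ therefore satisfies $\ord(z,W)\ge e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{arcs} we may assume that $z$ is an arc. Choose modular forms $f_j$ cutting out $V$. They vanish identically along $z$, so Theorem \ref{quant} gives a weakly special $W\subset\pi_g^{-1}(V)$ with $\ord(z,W)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deriv}]
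Choose $\partial$ by Lemma \ref{choice} with $k=\Qa$. By Lemma \ref{field} we may apply Proposition \ref{rigid} with $L=\C((t))$, $D=\partial$, $u=\sigma(z)$ and $S=\A$. The point $x=\pi(z)$ is Hodge generic and is not defined over $\C$, and $\partial x\ne0$ by Lemma \ref{transc}. The constants of $L$ contain $\Qa((t))$. So $u$ has transcendence degree at least $\dim G=g(2g+1)$ over $\C\cdot\Qa((t))$. Equality holds because $u$ lies in $\phi^{-1}(z)$, which has dimension $\dim G$.

Apply to $y_i\circ\rho$ any sequence of the algebraic vector fields on $P$ which are killed by $\theta$ and which lift, through $\phi$, the coordinate vector fields of Siegel space. We obtain rational functions on $P$, regular at $u(0)$. At $(\tau,\gamma)$ their values are the partial derivatives of $y_i\circ\gamma$ at $\gamma^{-1}\tau$. In particular their values at $u$ are the quantities in the theorem.

Near $u(0)$ these functions and $\phi$ together determine $\gamma$ and $\tau$. So $\phi$ and finitely many of them define a map which is quasi-finite on a Zariski neighbourhood of $u(0)$. Hence $u$ is algebraic over the field generated by $\C$, $z$ and the given quantities, and the theorem follows.
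\end{proof}

\begin{rem}\label{classical}
Theorem \ref{general} contains the theorem of \cite{PT}, whatever the field of definition of the algebraic subvariety. This is not an independent proof, as we have used Ax-Schanuel.

Let $W\subset\pi_g^{-1}(V)$ be an irreducible algebraic subvariety, defined over a countable field $k_0$. There are countably many pairs $(X,i)$ such that $X$ is special, $W\subset X$, and $W\to X_i$ is not constant. For each pair the map $W\to S_i$ is not algebraic, since otherwise $S_i$ would contain a subvariety of positive dimension with finite monodromy. So for a very general smooth point $\tau\in W$, none of the points $\pi_i(\tau_i)$ is defined over $k=\overline{k_0(\tau)}$.

The germ of $W$ at $\tau$ has a parametrisation over $k$. Apply Theorem \ref{general} to the arc given by Lemma \ref{arcs}. Then $e=\infty$, and $z_i$ must be constant for every $i\notin I$. Hence $W$ lies in a weakly special subvariety of $\pi_g^{-1}(V)$.
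\end{rem}

\section{Sharpness}

\subsection{The exponent}

The entries $w_{jl}$, $j\le l$, of $w=(z-i1_g)(z+i1_g)^{-1}$ are Harish-Chandra coordinates centred at $i1_g$. Let $z$ be the arc on which they equal $t,t^2,\dots,t^n$. It is defined over $\Qa$. Every proper weakly special subvariety $W$ through $i1_g$ lies in a hyperplane in these coordinates, so $\ord(z,W)\le n$.

For large even $d$, the modular forms of weight $d$ form a space of dimension $\gg_gd^n$. By linear algebra, some nonzero form vanishes along $z$ to order $\gg_gd^n$. So the bound in Theorem \ref{quant} is optimal apart from the value of $c(g)$.

\subsection{The field of coefficients}

Put $w=(z-i)/(z+i)$ on $\Hh_1$. Let $y$ be a rational function on the modular curve of level $3$, defined over $\Qa$, which is a local parameter at the image of $i$. Then
$$w=\lambda F(y),\qquad F\in y+y^2\,\Qa[[y]],\quad\lambda\in\C^\times.$$
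Indeed, the two eigenlines of complex multiplication are defined over $\Qa$ in de Rham cohomology. So $\sigma(i)$ differs from an algebraic frame by an element of ${\rm SL}_2(\C)$ fixing $\pm i$, and such an element multiplies $w$ by a scalar. The flat extension of an algebraic frame has algebraic Taylor coefficients in $y$, which gives the formula. After rescaling $y$ we may assume that $|\lambda|>1$.

Every proper weakly special subvariety of $\Hh_1^m\subset\Hh_m$ through $w=0$ satisfies an equation $w_j=0$, or $w_j=\zeta w_l$ with $j\ne l$ and $|\zeta|=1$. So the arc
$$(w_1,w_2)=(\lambda F(t),\lambda F(2t))$$
lies in no proper weakly special subvariety of $\Hh_1^2$. Its image, however, lies on the algebraic curve $y_2=2y_1$. Thus Theorem \ref{main} is false over $\Qa(\lambda)$.

\subsection{Ax-Schanuel}

Keep this notation, and consider the smooth analytic surface $W\subset\Hh_1^5$ given near $w=0$ by
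$$w_j=w_5\,\frac{F((j+1)w_4)}{w_4},\qquad j=1,2,3.$$
It is defined over $\Qa$. In the product of five modular curves, let $V$ be the component through the base point of
$$y_1/2=y_2/3=y_3/4.$$
It has dimension $3$.

On the curve $C\subset W$ given by $w_5=\lambda w_4$ we have $y_j=(j+1)w_4$ for $j=1,2,3$. So $C$ lies in the preimage of $V$. The tangent vector of $C$ at the origin is $(2\lambda,3\lambda,4\lambda,1,\lambda)$, whose entries have distinct nonzero absolute values. So $C$ lies in no proper weakly special subvariety of $\Hh_1^5$, although
$$\dim C=1>0=\dim W+\dim V-5.$$
For algebraic $W$ this is excluded by \cite{MPT}. Hence the Ax-Schanuel inequality does not extend to germs defined over $\Qa$.

\end{document}
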